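# Recognizing visibility graphs of simple polygons is ∃ℝ-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether a graph is the visibility graph of a simple polygon is complete for the existential theory of the reals, and in particular NP-hard. This holds whether or not the boundary cycle is given. It also holds for staircase, orthogonal, monotone and star-shaped polygons, and for terrains. We also construct visibility graphs on $N$ vertices for which every rational realization has a coordinate with $2^{\Omega(N)}$ bits.

## 1. Introduction

The *visibility graph* of a simple polygon joins two vertices when the segment between them lies in the polygon. The *recognition problem* asks whether a given graph arises in this way.

The complexity of this problem has been open since the 1980s [11]. The version with a prescribed boundary cycle is Problem 17 of The Open Problems Project [6], and recent work still lists recognition as open [19, 20]. Lubiw, Snoeyink and Vosoughpour [16] proved that visibility graphs are 2-dismantlable, and hence cop-win. They gave the open characterization and recognition problems as the reason this is significant.

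Recall that ∃ℝ is the class of problems that reduce in polynomial time to deciding an existential sentence over the reals. It contains NP and is contained in PSPACE.

### Previous results

- **Complexity.** Recognition lies in ∃ℝ (Everett [8]; see [14]). It was not known to be NP-hard or to lie in NP. Efficient algorithms exist for special classes such as spirals [9] and towers [5].
- **Characterizations.** Ghosh [10] proposed four necessary conditions, and Streinu [22] showed that they are not sufficient. Gibson, Krohn and Wang [12] characterized visibility graphs of pseudo-polygons.
- **Terrains and staircases.** Abello, Eğecioğlu and Kumar [1] introduced a necessary condition called persistence. Ameer et al. [2] found a persistent graph that no terrain realizes, and left recognition open.
- **Related problems.** ∃ℝ-completeness was known for point visibility graphs [4], for polygons *with holes* [3, 14], and for pairs of internal and external visibility graphs [3].
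- **Coordinates.** Lin and Skiena [15] gave visibility graphs that need a grid of exponential size. This left open whether polynomially many bits always suffice.

### New results

A *staircase polygon* is, up to a rigid motion, bounded by a segment of each positive coordinate axis and a chain of alternately rightward and downward edges. It is orthogonal, monotone and star-shaped.

**Theorem 1.** *From an existential sentence $\Phi$ over the reals one can compute in polynomial time a graph $G$ and a Hamiltonian cycle $\Gamma$ of $G$ such that:*

- *if $\Phi$ is true, then $G$ is the visibility graph of a staircase polygon with boundary $\Gamma$;*
- *if $\Phi$ is false, then $G$ is not the visibility graph of any simple polygon, with any boundary order.*

*Recognizing visibility graphs of simple polygons is ∃ℝ-complete, with or without a prescribed boundary cycle. The same holds for staircase, orthogonal, monotone and star-shaped polygons, and for polygons with no three vertices collinear.*

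**Theorem 2.** *Recognizing visibility graphs of terrains is ∃ℝ-complete, with or without a prescribed left-to-right order.*

**Theorem 3.** *For every $k\ge1$ there is a polygon visibility graph on $O(k)$ vertices such that every realization with rational coordinates has a coordinate with $\Omega(2^k)$ bits.*

Thus, unless NP = ∃ℝ, visibility graphs have no characterization by combinatorial witnesses that can be checked in polynomial time. The graphs in Theorem 1 have a vertex adjacent to all others, so they are trivially dismantlable.

For polygons in general position, Theorem 3 is optimal up to the constant in the exponent. Indeed, the order type determines the visibility graph, and every order type of $N$ points in general position can be realized with $2^{O(N)}$ bits [13].

### Idea of the proof

A peak of a terrain acts as a pinhole camera: vertices just behind it record the directions of distant vertices. We pass the image of four points around a closed circuit of four cameras, in such a way that its cross-ratio changes in a prescribed direction at every step. This forces an inequality between two views of the original four points.

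The inequality transfers an orientation from the last three of the points to the first three. Three such transfers prescribe the orientation of any triple, even if its points cannot see each other. This encodes order type realizability.

The use of cross-ratios in such reductions goes back to von Staudt and Mnëv [18]. Ameer et al. [2] earlier used visibility to force a multiplicative inequality on the horizontal gaps of a terrain. The correspondence between terrains, fans and staircases used in Section 7 is also known; see [1, 2].

## 2. Preliminaries

Two conventions for visibility are in use. In the *closed* convention, a line of sight may touch the boundary. In the *open* convention, it must be a side of the polygon or have its relative interior in the interior of the polygon. All our results hold in both.

Write $[abc]=\det(b-a,c-a)$. If $a,b,c$ have increasing $x$-coordinates, then $[abc]>0$ means that $b$ lies strictly below the segment $ac$. Write $m_A(p)$ for the slope of the line $Ap$. Then

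$$[App']=(x_p-x_A)(x_{p'}-x_A)\bigl(m_A(p')-m_A(p)\bigr).\tag{1}$$

A *terrain* is a sequence $v_1,\dots,v_h$ of points with strictly increasing $x$-coordinates. We write $v_i<v_j$ when $i<j$. Its visibility graph joins $v_i$ and $v_k$ if $[v_iv_jv_k]\ge0$ for all $i<j<k$. In the open convention these inequalities must be strict.

A terrain is *generic* if no three vertices are collinear. A graph with ordered vertices is *realizable* if it is the visibility graph of a generic terrain in that order.

**Lemma 4.** *The ordered visibility graph of any terrain, in either convention, is realizable.*

*Proof.* Apply $(x,y)\mapsto(x,y+\tau x^2)$. This adds $\tau(x_j-x_i)(x_k-x_i)(x_k-x_j)$ to $[v_iv_jv_k]$. For small $|\tau|>0$, nonzero brackets keep their signs, and zero brackets with $i<j<k$ take the sign of $\tau$. Choose $\tau>0$ in the closed convention and $\tau<0$ in the open one. ∎

**Lemma 5.** *In a generic terrain:*

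*(a) If $a<b<c$ and $b$ sees both $a$ and $c$, then $a$ sees $c$ if and only if $[abc]>0$, that is, if and only if $m_b(a)<m_b(c)$.*

*(b) If $A$ sees $p$ and $p'$, where $p<p'$ lie on the same side of $A$, then $m_A(p)<m_A(p')$.*

*Proof.* For (a), the vertices between $a$ and $c$ lie on or below the path $a,b,c$. For (b), $A$ sees the farther of the two points over the nearer one, which gives $[App']>0$. In both cases, (1) converts the bracket inequality into one of slopes. ∎

**Lemma 6.** *Suppose $n\ge2$ and $[zp_ip_j]>0$ for all $1\le i<j\le n$. Then a projective map takes $p_1,\dots,p_n$ to points with increasing $x$-coordinates and preserves the sign of every $[p_ip_jp_k]$.*

*Proof.* An orientation-preserving affine map takes $z,p_1,p_n$ to $(0,0),(-1,-1),(1,-1)$. Every $p_i$ then has $y_i<0$. Now apply $(x,y)\mapsto(-x/y,-1/y)$. This turns counterclockwise order around $z$ into left-to-right order, and it divides $[p_ip_jp_k]$ by $|y_iy_jy_k|$. ∎

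An *ordered system* $\Sigma$ consists of an integer $n$ and $K\ge1$ constraints $(i,j,k,\sigma)$, where $1\le i<j<k\le n$ and $\sigma=\pm1$. A *solution* is a sequence $p_1,\dots,p_n$ of points with increasing $x$-coordinates such that $\sigma[p_ip_jp_k]>0$ for every constraint.

The only hardness result we use is the theorem of Mnëv [18] and Shor [21]; see also [17]. It says that the following problem is ∃ℝ-complete: given an alternating assignment $\omega$ of signs $\pm1$ to all triples of distinct indices, decide whether some planar point set has exactly these orientations.

**Lemma 7.** *Solvability of ordered systems is ∃ℝ-hard.*

*Proof.* Given $\omega$, look for a numbering $0,\dots,n$ of its indices with $\omega(0,i,j)=+1$ for all $0<i<j$. This takes polynomial time: for each choice of the index $0$, test whether a tournament is transitive.

If $\omega$ is realizable, a vertex of the convex hull provides such a numbering. So if there is none, output two contradictory constraints. Otherwise output the constraints given by $\omega$ on $1,\dots,n$.

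A realization of $\omega$ gives a solution by Lemma 6. Conversely, a solution extends to a realization of $\omega$ by placing $p_0$ sufficiently high on the $y$-axis. ∎

## 3. Two facts about cross-ratios

For $u_1<u_2<u_3<u_4$, put

$$\chi(u)=\frac{(u_2-u_1)(u_4-u_3)}{(u_3-u_1)(u_4-u_2)}.$$

Two such quadruples have the same value of $\chi$ exactly when a Möbius map takes one to the other.

Differentiating $\log\chi$ shows that $\partial\chi/\partial u_i$ has sign $(-1)^i$. The increasing quadruples form a convex set, so we obtain the first fact.

**Lemma 8.** *Let $\sigma=\pm1$ and $e_i=\sigma(-1)^i$. If $u,u'$ are increasing quadruples with $e_i(u_i-u_i')>0$ for all $i$, then $\sigma\chi(u)>\sigma\chi(u')$.*

A point $A$ *views* a quadruple $P=(p_1,\dots,p_4)$ of points if the $p_i$ lie all to the left or all to the right of $A$, and $m_A(p_1)<\dots<m_A(p_4)$. Let $\chi_A(P)$ be the value of $\chi$ on these four slopes. By (1),

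$$\chi_A(P)=\frac{[Ap_1p_2][Ap_3p_4]}{[Ap_1p_3][Ap_2p_4]},$$

and all four brackets are positive.

Call $P$ a *$\sigma$-zigzag* if $\sigma[p_1p_2p_3]>0>\sigma[p_2p_3p_4]$. The second fact compares two views of a zigzag. It also allows the last three points to be collinear.

**Lemma 9.** *Suppose $A$ and $B$ view $P$, and $[ABp_1]$ and $[ABp_4]$ both have sign $\nu\in\{\pm1\}$. If $\sigma[p_1p_2p_3]>0\ge\sigma[p_2p_3p_4]$, then*

$$\sigma\nu\,\bigl(\chi_A(P)-\chi_B(P)\bigr)>0.$$

*Proof.* Abbreviate $p_i$ to $i$. Then

$$\frac{\chi_A(P)}{\chi_B(P)}=\frac{[A12][B13]}{[A13][B12]}\cdot\frac{[A34][B24]}{[A24][B34]}.$$

Apply the identity $\det(u,a)\det(v,b)-\det(v,a)\det(u,b)=\det(u,v)\det(a,b)$, first with origin $p_1$ and then with origin $p_4$. It gives

$$[A12][B13]-[A13][B12]=[123][AB1],$$

$$[A34][B24]-[A24][B34]=-[234][AB4].$$

If $\sigma\nu=1$, the first factor of the ratio exceeds $1$ and the second is at least $1$. If $\sigma\nu=-1$, the first lies in $(0,1)$ and the second in $(0,1]$. ∎

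## 4. The ordered graph

Fix an ordered system $\Sigma$. We construct an ordered graph $H=H(\Sigma)$.

### Tests

Start with vertices $p_1,\dots,p_n$. For each constraint $(i,j,k,\sigma)$, add three new vertices $a,b,c$ and create three *tests* of sign $\sigma$. Their quadruples are

$$(p_i,p_j,p_k,a),\qquad(p_j,p_k,a,b),\qquad(p_k,a,b,c).$$

For each test, with quadruple $Q=(q_1,\dots,q_4)$, add twelve new vertices

$$R=(r_1,\dots,r_4),\qquad S=(s_1,\dots,s_4),\qquad T=(t_1,\dots,t_4),$$

and put $e_i=\sigma(-1)^i$.

### Vertex order

Fix an order of the constraints and an order of the tests. The vertex sequence has four consecutive *parts*, each containing a list of *blocks*.

| Part | Blocks, from left to right |
|---|---|
| left wall | $(p_1),\dots,(p_n)$, then the triple $(a,b,c)$ of each constraint |
| first floor | the quadruple $R$ of each test |
| second floor | the quadruple $S$ of each test |
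| right wall | the quadruple $T$ of each test |

In each part, insert a new vertex, called a *post*, before the first block, between consecutive blocks, and after the last block. There are $2n+49K+4$ vertices in all.

For a given test, let $A,B$ be the posts flanking $R$, and let $C,D$ be those flanking $S$. Thus

$$Q<A<R<B<C<S<D<T.$$

The pairs $q_ir_i$, $r_it_i$, $q_is_i$ and $s_it_i$ are called *matched*. Their *pivots* are $A$, $B$, $C$ and $D$, respectively.

### Edges

The edges of $H$ are exactly the following.

- **(E1)** Any two posts are adjacent.
- **(E2)** Every block vertex is adjacent to the two posts flanking its block.
- **(E3)** Every wall vertex is adjacent to all floor posts and to all vertices of the other wall.
- **(E4)** Consecutive vertices of a block are adjacent. In addition, the blocks of constraints and tests of sign $+1$ have the edges $ac$, $r_2r_4$, $s_1s_3$, $t_1t_3$. Those of sign $-1$ have the edges $r_1r_3$, $s_2s_4$, $t_2t_4$.
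- **(E5)** In each test, $r_i$ and $s_i$ are adjacent to all vertices before $q_i$ and to all vertices after $t_i$.
- **(E6)** In each test, $q_ir_i$ and $r_it_i$ are edges if $e_i=-1$, and $q_is_i$ and $s_it_i$ are edges if $e_i=+1$.

Consecutive vertices of $H$ are always adjacent. The next two sections prove the following.

**Proposition 10.** *$H(\Sigma)$ is realizable if and only if $\Sigma$ has a solution. In every generic terrain realizing $H(\Sigma)$, the points $p_1,\dots,p_n$ form a solution.*

## 5. From a terrain to a solution

Take a generic terrain realizing $H$, and fix a test. By (E2), (E3) and Lemma 5(b):

- $A$ views $Q$ and $R$;
- $B$ views $R$ and $T$;
- $D$ views $T$ and $S$;
- $C$ views $S$ and $Q$.

The edges $AB$, $Bt_i$, $CD$ and $q_iC$ give, respectively,

$$[ABr_i]<0,\qquad[BDt_i]>0,\qquad[DCs_i]>0,\qquad[ACq_i]>0.\tag{2}$$

Apply Lemma 5(a) to the edges and non-edges prescribed by (E4) and (E6). We obtain seven conditions.

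- **(C1)** $e_i\bigl(m_A(q_i)-m_A(r_i)\bigr)>0$ for all $i$.
- **(C2)** $R$ is a $(-\sigma)$-zigzag.
- **(C3)** $e_i\bigl(m_B(r_i)-m_B(t_i)\bigr)>0$ for all $i$.
- **(C4)** $T$ is a $\sigma$-zigzag.
- **(C5)** $e_i\bigl(m_D(t_i)-m_D(s_i)\bigr)>0$ for all $i$.
- **(C6)** $S$ is a $\sigma$-zigzag.
- **(C7)** $e_i\bigl(m_C(s_i)-m_C(q_i)\bigr)>0$ for all $i$.

Use Lemma 8 for the odd-numbered conditions, and Lemma 9 with (2) for the even-numbered ones. This gives

$$\begin{aligned}\sigma\chi_A(Q)&>\sigma\chi_A(R)>\sigma\chi_B(R)>\sigma\chi_B(T)\\&>\sigma\chi_D(T)>\sigma\chi_D(S)>\sigma\chi_C(S)>\sigma\chi_C(Q).\end{aligned}$$

Hence

$$\sigma\chi_A(Q)>\sigma\chi_C(Q).\tag{3}$$

If $Q$ were a $(-\sigma)$-zigzag, Lemma 9 and (2) would give the opposite inequality. Since the terrain is generic, it follows that

$$\sigma[q_2q_3q_4]>0\quad\Longrightarrow\quad\sigma[q_1q_2q_3]>0.\tag{4}$$

Now consider a constraint $(i,j,k,\sigma)$. By (E4) and Lemma 5(a), its block satisfies $\sigma[abc]>0$. Applying (4) to its three tests in reverse order gives

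$$\sigma[p_kab]>0,\qquad\sigma[p_jp_ka]>0,\qquad\sigma[p_ip_jp_k]>0.$$

So $p_1,\dots,p_n$ solve $\Sigma$.

## 6. From a solution to a terrain

Let $(x_i,y_i)$, $1\le i\le n$, be a solution of $\Sigma$, translated so that $x_n<-1$. By Lemma 4, it suffices to build a terrain whose visibility graph in the closed convention is $H$. We start with a degenerate terrain and perturb it.

Call a pair of vertices *clear* if all vertices between them lie strictly below their segment. Call it *blocked* if some vertex between them lies strictly above their segment. Both properties survive small perturbations.

### Step 1: a degenerate terrain

The graph of the convex function $f(x)=\max(|x|,\,2|x|-1)$ has four pieces. They lie on the lines

$$L_1:y=-2x-1,\qquad L_2:y=-x,\qquad L_3:y=x,\qquad L_4:y=2x-1.$$

In the relative interiors of these pieces place, respectively, the left wall, the posts of the first floor, the posts of the second floor, and the right wall. Respect the vertex order, and give $p_i$ the $x$-coordinate $x_i$. The right wall must be placed with care, as follows.

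Let $\lambda(u)\in L_1$ and $\rho(u)\in L_4$ be the points with $x$-coordinates

$$\frac{1-u}{u-3}\qquad\text{and}\qquad\frac{1-u}{1-3u},$$

respectively. These are projective parametrizations of the two lines. The map $\lambda$ traverses the first piece from left to right as $u$ runs through $(3,\infty)$. The map $\rho$ traverses the last piece from left to right as $u$ runs through $(0,\frac13)$. Also,

$$\lambda(\infty),\rho(\infty)\in L_2,\qquad\lambda(0),\rho(0)\in L_3.\tag{5}$$

For each test, write $q_i=\lambda(u_i)$. Choose a number $\mu>0$ with $\mu u_4<\frac13$, and put $t_i=\rho(\mu u_i)$. Choose these numbers from the last test to the first, each sufficiently small. Then the blocks $T$ occupy disjoint intervals in the required order. Place the posts of the right wall around them.

For each test, parametrize the lines through its four pivots:

- $A[u]$ and $C[u]$ join $A$ and $C$, respectively, to $\lambda(u)$;
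- $B[u]$ and $D[u]$ join $B$ and $D$, respectively, to $\rho(\mu u)$.

The slope of each line is a Möbius function of $u$. It is increasing on a neighbourhood of $[u_1,u_4]$, because the pivots lie strictly above $L_1$ and $L_4$. By (5),

$$A[\infty]=B[\infty]=L_2,\qquad C[0]=D[0]=L_3.\tag{6}$$

Finally, put

$$r_i=A[u_i]\cap B[u_i],\qquad s_i=C[u_i]\cap D[u_i].$$

We check that these points are in the required order. By convexity of $f$, the slopes of $A[u_i]$ and $B[u_i]$ are $-1-d_i$ and $-1+d_i'$ with $d_i,d_i'>0$. So $r_i$ lies strictly below the segment $AB$, at $x$-coordinate

$$\frac{d_ix_A+d_i'x_B}{d_i+d_i'}.$$

As $i$ increases, $d_i$ decreases and $d_i'$ increases. Hence $A<r_1<\dots<r_4<B$. The same argument applies to $S$. We now have a terrain in which each matched pair is collinear with its pivot.

### Step 2: the visibilities that are already correct

First take two vertices in different parts, neither of them in a floor block. They lie in the interiors of different pieces of the graph of $f$, and all vertices lie on or below that graph. So the pair is clear, in agreement with (E1) and (E3).

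Next take a vertex $v\in\{r_i,s_i\}$ of a floor block. Let $X$ be the post immediately to the left of its block, and let $\ell$ be the line through $q_i,X,v$.

Every vertex strictly between $q_i$ and $v$, other than $X$, lies strictly below $\ell$. For vertices before $X$ this follows from convexity of $f$. For vertices after $X$ it follows because slopes from $X$ increase along the block. Consequently:

- The pair $Xv$ is clear.
- If $q_i<w<X$, then $wv$ is blocked by $X$.
- If $w<q_i$, then $wv$ is clear. Indeed, $w$ lies strictly above $\ell$, and the vertices between $w$ and $v$ lie on or below the path $w,q_i,v$.
- For the matched pair $q_iv$, every intermediate vertex except the pivot lies strictly below the segment.

The same reasoning applies to the right of $v$, with $t_i$ in place of $q_i$. This agrees with (E2) and (E5).

Now raise all posts of both walls by the same amount $\delta>0$, small enough to preserve the strict relations just listed. On each wall, the block vertices lie on one line and the posts on a higher parallel line. A block vertex therefore forms a clear pair with each of its flanking posts. It forms a blocked pair with every other vertex of that wall outside its block.

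**The posts will not move again.** Between two posts of the same part, all posts lie on the joining segment and all block vertices lie strictly below it. Such posts see each other in the closed convention, and continue to do so when block vertices move slightly.

We have shown that, after any sufficiently small movement of the block vertices:

> (∗) The vertex order is correct. The visibility graph agrees with $H$, except possibly on matched pairs and on pairs inside a block. A matched pair is visible exactly when its pivot is not above its segment.

All remaining movements will tend to zero with a parameter $\varepsilon>0$. For small $\varepsilon$ they therefore preserve (∗). They also preserve (2) and the viewing relations listed at the start of Section 5, which hold in the present terrain.

### Step 3: the left wall

Move $p_i$ to $(x_i,\,f(x_i)+\varepsilon y_i)$. These points are an orientation-preserving affine image of the given solution, so they solve $\Sigma$.

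For a constraint $(i,j,k,\sigma)$, write $(z_1,\dots,z_6)=(p_i,p_j,p_k,a,b,c)$. For $l=1,2,3$ in turn, suppose that $\sigma[z_lz_{l+1}z_{l+2}]>0$. This holds for $l=1$. Make two moves.

1. Move $z_{l+3}$ vertically onto the line $z_{l+1}z_{l+2}$. By Lemma 9 and (2), inequality (3) now holds for the test with quadruple $(z_l,\dots,z_{l+3})$.
2. Add $\sigma\varepsilon'$ to the height of $z_{l+3}$, where $0<\varepsilon'<\varepsilon$ is small enough to preserve (3). Now $\sigma[z_{l+1}z_{l+2}z_{l+3}]>0$.

All these movements are $O(\varepsilon)$, and different constraints move different vertices. At the end, (3) holds for every test. Also $\sigma[abc]>0$ for every constraint, so the blocks of the left wall have the correct visibilities.

### Step 4: closing each circuit

Fix a test. We move only its own blocks $R,S,T$, so different tests do not interfere.

Define $\alpha_i$ and $\gamma_i$ by $q_i\in A[\alpha_i]\cap C[\gamma_i]$. Both tend to $u_i$ as $\varepsilon\to0$. By (3) and Möbius invariance,

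$$\sigma\chi(\alpha)-\sigma\chi(\gamma)>0,$$

and this difference tends to zero. Near $(u_1,\dots,u_4)$, the derivative of $\sigma\chi$ in the direction $e=(e_1,\dots,e_4)$ is bounded below by a positive constant. So there is $\theta>0$, tending to zero, with

$$\chi(\gamma+\theta e)=\chi(\alpha).$$

Let $g$ be the Möbius map with $g(\alpha_i)=\gamma_i+\theta e_i$ for all $i$. It tends to the identity, so we can write

$$g(u)=\frac{u+\kappa_1}{\kappa_2u+\kappa_3},\qquad(\kappa_1,\kappa_2,\kappa_3)\to(0,0,1).$$

Then $g=g_2\circ g_1$, where

$$g_1(u)=\frac{u+\kappa_1}{\kappa_3-\kappa_1\kappa_2},\qquad g_2(u)=\frac{u}{1+\kappa_2u}.$$

Both maps tend to the identity. The map $g_1$ fixes $\infty$, and $g_2$ fixes $0$.

Put $\beta_i=g_1(\alpha_i)$ and move the three blocks to

$$r_i=A[\alpha_i]\cap B[\beta_i],\qquad t_i=\rho(\mu\beta_i),\qquad s_i=D[\beta_i]\cap C[g_2(\beta_i)].$$

These positions tend to those of Step 1.

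Each of $R,S,T$ is collinear. For $T$ this is immediate. For $R$ and $S$ we use a classical fact: if a projective correspondence between two pencils of lines fixes their common line, then the other corresponding lines meet in collinear points. (Send the two centres to infinity along the coordinate axes. The correspondence becomes an affine function, whose graph is a line.) By (6), the fact applies to $A[u]\mapsto B[g_1(u)]$ and to $D[u]\mapsto C[g_2(u)]$.

Thus (C1)–(C6) hold with every inequality replaced by equality. Condition (C7) holds strictly, since $g_2(\beta_i)=\gamma_i+\theta e_i$ and the slope of $C[u]$ increases with $u$.

### Step 5: making the conditions strict

Perform the following moves in order. Take each smaller than $\varepsilon$ and small enough to preserve all strict relations obtained so far.

| Slide | along their lines through | to obtain |
|---|---|---|
| $s_1,s_4$ | $D$ | (C6) |
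| all $s_i$ | $C$ | (C5) |
| $t_1,t_4$ | $B$ | (C4) |
| all $t_i$ | $D$ | (C3) |
| $r_1,r_4$ | $A$ | (C2) |
| all $r_i$ | $B$ | (C1) |

Each move preserves the equalities in the lower-numbered conditions. It remains to check that each move can achieve its aim.

In the second, fourth and sixth moves, the moving point is not collinear with the two pivots involved, by (2). Sliding it along its line through one pivot therefore changes its slope from the other pivot in whichever direction we choose.

In the other three moves, the block is collinear. The sliding lines are transverse to the line of the block, because the pivot views the block. To obtain a $(+1)$-zigzag, first slide the fourth point below the line of the block. This blocks the pair consisting of the first and fourth points. Then slide the first point above the line, by so little that this pair stays blocked. To obtain a $(-1)$-zigzag, exchange the roles of the first and fourth points. In both cases the block has exactly the edges prescribed by (E4).

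Now (C1), (C3), (C5) and (C7) say that each pivot is strictly below its matched segment when (E6) prescribes an edge, and strictly above it otherwise. By (∗), the visibility graph is $H$ for sufficiently small $\varepsilon$. This proves Proposition 10. ∎

## 7. From ordered terrains to polygons

We now remove the need to prescribe an order. Let $H$ be any ordered graph on $h\ge2$ vertices in which consecutive vertices are adjacent. Define three graphs.

- The graph $J$ has vertex sequence $o_0,H_1,o_1,H_2,o_2,H_3,o_3$, where each $H_j$ is a copy of $H$. Besides the edges of the copies, the vertices $o_0,\dots,o_3$ form a clique, and $o_{j-1}$ and $o_j$ are adjacent to all of $H_j$.
- The graph $J'$ is obtained by inserting a new vertex, called a *pit*, between each two consecutive vertices of $J$. The pit is adjacent to just these two vertices. All edges of $J$ are kept.
- The graph $G=G(H)$ is obtained from $J'$ by adding a vertex $z$ adjacent to all others.

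The graph $G$ has $6h+8$ vertices. Let $\Gamma$ be the cycle consisting of $z$ followed by the vertex sequence of $J'$.

**Proposition 11.** *In either convention, the following are equivalent.*

1. *$H$ is realizable.*
2. *$J'$ is the visibility graph of a terrain in the given order.*
3. *$J'$ is the visibility graph of a terrain in some order.*
4. *$G$ is the visibility graph of a staircase polygon with boundary $\Gamma$.*
5. *$G$ is the visibility graph of some simple polygon.*

*Proof.* The implications 2 ⇒ 3 and 4 ⇒ 5 are trivial. For 3 ⇒ 5, close the terrain with an apex sufficiently high above the middle of its $x$-range. The apex sees every vertex, and the other visibilities are unchanged.

**1 ⇒ 2.** Place three translates of a realization of $H$ side by side. Put $o_0,\dots,o_3$ around them at a common, sufficiently large height. In the closed convention, this terrain has visibility graph $J$. Make it generic by Lemma 4. Then compress it vertically until all slopes between vertices lie in $(-1,1)$.

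Between consecutive vertices $v<v'$, insert the pit $w$ so that $vw$ has slope $-1$ and $wv'$ has slope $+1$. The pit lies strictly below $vv'$, so visibilities among the vertices of $J$ do not change. Every vertex after $v'$ lies strictly below the line $wv'$, and every vertex before $v$ lies strictly below the line $vw$. Hence $w$ sees only $v$ and $v'$. In this terrain every edge of $J'$ is clear and every non-edge is blocked.

**1 ⇒ 4.** Continue with the same terrain. Let $z$ be the intersection of the line of slope $+1$ through $o_0$ and the line of slope $-1$ through $o_3$. This closes the terrain to a staircase polygon with sides of slopes $\pm1$.

All vertices other than $z,o_0,o_3$ lie strictly inside the right angle at $z$, so the two new sides obstruct no line of sight. For each such vertex $v$, the rectangle with diagonal $zv$ and sides of slopes $\pm1$ lies in the polygon. Hence $z$ sees every vertex, and the visibility graph is $G$.

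**5 ⇒ 1.** Let $P$ be a simple polygon with visibility graph $G$. We use two elementary facts.

- **(F1)** The triangle spanned by three pairwise visible vertices lies in $P$, because its boundary does and $P$ has no holes.
- **(F2)** No vertex is collinear with all its neighbours in $G$, because it is a corner of a nondegenerate triangle in a triangulation of $P$ by diagonals.

*One copy of $H$ appears in order.* Deleting $z$ from the boundary cycle leaves a Hamiltonian path of $J'$. Every pit that is not an end of this path uses both its edges in $J'$.

The three stretches from $o_{j-1}$ to $o_j$ have disjoint sets of pits, and the path has only two ends. So in some stretch no pit is an end. That stretch is a subpath

$$v_0,w_0,v_1,w_1,\dots,v_h,w_h,v_{h+1}$$

of the boundary. Here the $w_i$ are pits, $v_1,\dots,v_h$ induce $H$ in its given order, and $v_0v_{h+1}$ is an edge of $G$. After a reflection, we may assume that the interior of $P$ lies to the left of this subpath.

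*The copy spans an angle less than $\pi$ at $z$.* For each directed side $ab$ of the subpath, the triangle $zab$ lies in $P$ by (F1). Thus $[zab]\ge0$. So the polar angle around $z$, followed continuously along the subpath, is nondecreasing. Let $\varphi_i$ be its value at $v_i$.

If $\varphi_i=\varphi_{i+1}$, then $w_i$ is collinear with its three neighbours $z,v_i,v_{i+1}$, contrary to (F2). So the $\varphi_i$ increase strictly.

If $\varphi_{h+1}-\varphi_0>\pi$, then the triangles $zab$ and the triangle $zv_0v_{h+1}$ together cover a neighbourhood of $z$. They all lie in $P$ by (F1), which is impossible because $z$ is on the boundary. Therefore

$$\varphi_1<\dots<\varphi_h<\varphi_1+\pi.$$

*The copy obeys the visibility rule for terrains.* Let $1\le i<k\le h$ with $k\ge i+2$.

Suppose $v_i$ sees $v_k$. By (F1), the triangle $zv_iv_k$ has no vertex in its interior. Hence $[v_iv_jv_k]\ge0$ for all $i<j<k$. In the open convention these inequalities are strict, since $v_j$ cannot lie on the segment $v_iv_k$.

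Conversely, suppose these inequalities hold. Then the segment $v_iv_k$ lies in the union of the triangles $zv_jv_{j+1}$ for $i\le j<k$. This union lies in $P$ by (F1). If the inequalities are strict, the relative interior of the segment lies in the interior of the union. So $v_i$ sees $v_k$ in the respective convention.

By Lemma 6, a projective image of $v_1,\dots,v_h$ is a terrain with ordered visibility graph $H$. By Lemma 4, $H$ is realizable. ∎

**Proof of Theorems 1 and 2.** Given $\Phi$, compute $\Sigma$ by Lemma 7, and then compute $H(\Sigma)$, $J'$, $G$ and $\Gamma$. Propositions 10 and 11 give the two assertions about $G$ in Theorem 1. They also give hardness for terrains, using $J'$.

Hardness follows for every class of simple polygons that contains the staircase polygons. In the staircase we constructed, every visible pair is a side or a proper diagonal, and every other segment between vertices meets the exterior. A small perturbation therefore preserves its visibility graph. This gives hardness for polygons in general position.

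Membership in ∃ℝ is standard [8]. Guess the order and the real coordinates, together with a direction or a kernel point where the class requires one. Everything can then be verified in polynomial time on a real RAM, which implies membership in ∃ℝ [7]. ∎

## 8. The size of the coordinates

We prove Theorem 3. The idea of forcing large coordinates by repeated squaring is from [13]. We give a version with only $O(k)$ constraints.

**A system that squares.** Work in a plane with coordinates $(\xi,\eta)$ and origin $O$. Impose the following conditions on points $U,E,E',Z_0,\dots,Z_k$ and $V_i,W_i$ for $0\le i<k$.

1. $U$ has positive coordinates and lies strictly inside the counterclockwise triangle $OEE'$. Also $\eta(E)<0$ and $\xi(E')<0$.
2. $\xi(Z_0)>\xi(E)$, $\eta(Z_0)>\eta(E')$ and $[OUZ_0]>0$.
3. $0<\xi(V_i)<\xi(U)$ and $\eta(V_i)>\eta(Z_i)$.
4. $\eta(W_i)>\eta(Z_i)$ and $[OUW_i]<0$.
5. $\xi(Z_{i+1})>\xi(W_i)$ and $[OV_iZ_{i+1}]>0$.

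These conditions can be satisfied. Take $U=(1,1)$, $E=(4,-1)$, $E'=(-1,4)$ and $Z_0=(5,6)$, and then choose $V_i,W_i,Z_{i+1}$ in turn.

In any solution, rescale the axes so that $U=(1,1)$. By condition 1, $\xi+\eta>2$ at $E$ or at $E'$. Hence $\xi(E)>2$ or $\eta(E')>2$, and condition 2 gives $\eta(Z_0)>2$. Conditions 3–5 give

$$\eta(Z_{i+1})>\xi(Z_{i+1})\,\frac{\eta(V_i)}{\xi(V_i)}>\eta(Z_i)^2.$$

So, in the original scale,

$$\eta(Z_k)/\eta(U)>2^{2^k}.\tag{7}$$

**Conversion to an ordered system.** Treat $O$ as a variable point and add two points $X,Y$. Require $[pXY]>0$ for every other point $p$. Replace each comparison $\xi(p)<\xi(q)$ by $[pqY]>0$, and each comparison $\eta(p)<\eta(q)$ by $[pqX]<0$. A comparison with zero is a comparison with $O$.

All conditions are now strict orientation constraints. They are satisfied by taking $X$ and $Y$ far out on the positive axes. Conversely, given any solution, define

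$$\xi(p)=\frac{[OpY]}{[pXY]},\qquad\eta(p)=\frac{[OXp]}{[pXY]}.$$

This projective map sends $O$ to the origin and $X,Y$ to infinity along the positive axes. It preserves orientation on the half-plane $[pXY]>0$. So conditions 1–5 hold in these coordinates, and (7) becomes

$$\frac{[OXZ_k]\,[UXY]}{[Z_kXY]\,[OXU]}>2^{2^k}.\tag{8}$$

Choose one solution with distinct $x$-coordinates and number its points from left to right. This yields a solvable ordered system $\Sigma_k$ with $O(k)$ points and constraints, all of whose solutions satisfy (8). The graph $G_k=G(H(\Sigma_k))$ is a polygon visibility graph on $O(k)$ vertices.

**The lower bound.** Suppose $G_k$ has a rational realization whose numerators and denominators are bounded in absolute value by an integer $M\ge2$. All implied constants below are independent of $k$.

The proof of 5 ⇒ 1 in Proposition 11 produces a terrain for $H(\Sigma_k)$ by means of Lemma 6. Each of its coordinates is a fixed rational function of four polygon vertices. So its numerators and denominators are at most $M^{O(1)}$, and its nonzero brackets have absolute value at least $M^{-O(1)}$. Lemma 4 therefore applies with $\tau=\pm M^{-c}$ for an absolute integer constant $c$.

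By Proposition 10, the resulting generic terrain contains a solution of $\Sigma_k$ whose numerators and denominators are at most $M^{O(1)}$. The left side of (8) is then at most $M^{O(1)}$. Hence $\log M=\Omega(2^k)$. ∎
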